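\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\CL}{\mathcal{C}}
\newcommand{\PH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\Aper}{A_{\mathrm{per}}}
\newcommand{\Acrit}{A_{\mathrm{crit}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}

\title{On bumping of hyperbolic components: finiteness and its failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

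\begin{abstract}
We study how many hyperbolic components of degree $d$ polynomials can have a common boundary point.
We prove that every polynomial lies on the boundary of only finitely many {\em bounded} hyperbolic components, and we bound their number polynomially in the ray periods of its parabolic and post-critical cycles.
For unbounded components, finiteness holds if and only if $d\leq 3$: in each degree $d\geq 4$ we construct a point on the boundary of the main hyperbolic component at which infinitely many hyperbolic components meet.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $\MP_d$ be the space of monic and centered polynomials of degree $d\geq 2$.
A polynomial is {\em hyperbolic} if each of its critical points is attracted to an attracting cycle or to infinity.
The connected components of the set of such maps are the {\em hyperbolic components}, and two of them {\em bump} if their closures meet.
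A bounded component by itself is a topological cell \cite{Mil12}, but much less is known about how different components fit together when $d\geq 3$.
A basic question is whether infinitely many of them can bump at one point.
We answer this question in every degree.
\begin{itemize}
\item Only finitely many bounded components can bump at a point. Their number has an effective bound, although for $d\geq 3$ no bound depends on the degree alone.
\item Infinitely many unbounded components can bump at a point if and only if $d\geq 4$.
\end{itemize}
The precise statements follow. Throughout, $C$ denotes a positive constant that depends only on $d$ and may change from one occurrence to the next.

\subsection*{Bounded components}
A hyperbolic component is bounded exactly when it lies in the connectedness locus $\CL_d$, which is compact.
For $f\in \CL_d$, let $N(f)$ be the number of bounded hyperbolic components whose closures contain $f$.
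Let $q(f)$ be the largest period of a periodic external ray that lands at a parabolic point or at a point in the forward orbit of a critical point. We set $q(f)=1$ if there is no such ray.

\begin{theorem}\label{thm:finite}
Every $f\in \CL_d$ lies in the closure of only finitely many bounded hyperbolic components. More precisely,
$$
N(f)\leq C\, q(f)^{C}.
$$
\end{theorem}

There is no hypothesis on $f$: it may have recurrent critical points, Cremer points or Siegel disks.
Polynomial growth in $q(f)$ does occur, and in the absence of parabolic cycles we find the exact exponent.

\begin{theorem}\label{thm:sharp}
Let $d\geq 3$. If $f\in\CL_d$ has no parabolic cycle, then $N(f)\leq C\, q(f)^{d-2}$.
Conversely, for each $q\geq 2$ there is a post-critically finite $f\in \CL_d$ with $q(f)=q$ and
$$
N(f)\geq \binom{q+d-3}{d-2}.
$$
\end{theorem}

The main difficulty in Theorem \ref{thm:finite} comes from parabolic points.
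As we approach $f$ from a component $\PH$, the periodic rays may run through the parabolic basins of $f$, and their preimages may then pass on either side of the critical points.
We show that the limiting rays form an invariant graph, whose edges project to disjoint simple closed curves of bounded extremal length in the \'Ecalle cylinders of $f$.
The homotopy classes of these curves, together with a bounded number of choices at the critical points, determine $\PH$.

\subsection*{Unbounded components}
Let $\PH_d$ be the main hyperbolic component, i.e., the one containing $z^d$.

\begin{theorem}\label{thm:infinite}
For every $d\geq 4$ there is a polynomial $f\in\partial\PH_d$ that lies on the boundary of infinitely many hyperbolic components of $\MP_d$.
For $d\leq 3$, every polynomial lies in the closure of only finitely many hyperbolic components.
\end{theorem}

The components that we construct have exactly one escaping critical point, so Theorem \ref{thm:finite} fails as soon as one critical point is allowed to escape.
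They are distinguished by their {\em depth}: the least $k$ such that the $k$-th iterate sends all critical points into periodic Fatou components.
The depth is also constant on each hyperbolic component of the space $\Rat_d$ of rational maps, so we obtain

\begin{cor}
For every $d\geq 4$, some rational map lies on the boundary of infinitely many hyperbolic components of $\Rat_d$.
\end{cor}

The construction starts from a parabolic fixed point with $q$ petals which is also a critical value.
This critical value can escape along any of $q$ rays, and we arrange that $q-1$ of these choices give different depths.
The depths do not depend on $q$, so we can let $q\to\infty$.

We do not know the optimal exponent in Theorem \ref{thm:finite}, nor whether infinitely many components of $\Rat_d$ with connected Julia sets can bump at a point.

\subsection*{Comparisons with Kleinian groups}
Bumping of components of deformation spaces was discovered by Anderson and Canary \cite{AC96}.
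For manifolds with incompressible boundary, the pairs of components that bump were characterized in \cite{ACM00}, and Holt showed that arbitrarily many components can bump at one point \cite{Hol03}.
Theorem \ref{thm:sharp} is an analogue of Holt's result. Here the bumping is caused by critical relations and needs no parabolic point.

\subsection*{Notes and references}
At most two hyperbolic components of the Mandelbrot set meet at a point, and they do so only at parabolic parameters \cite{DH85, Sch00}.
Roesch described the intersections in the one-parameter family with a fixed critical point of maximal order \cite{Roe07}.
In the full space $\MP_d$, Luo classified the geometrically finite maps on $\partial\PH_d$ and the satellite components of $\PH_d$ \cite{Luo21}, Gao and Zeng studied finite chains of bumping components \cite{GZ26}, and Gao, Wang and Wang studied the boundary of a single bounded component \cite{GWW25}.
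We are not aware of an earlier finiteness theorem in $\MP_d$ for $d\geq 3$, or of an earlier example of infinite bumping.

The description of the limit of a periodic ray by arcs in parabolic basins is due to Petersen and Zakeri \cite{PZ23}. Related limiting arguments appear in \cite{Kiw97} and \cite[\S 6]{Luo21}.
In \S\ref{sec:rays} we reprove the part that we need, for several rays at once.
The colorings used in \S\ref{sec:count} are a variant of critical portraits \cite{Kiw97, Poi09}.
Theorem \ref{thm:infinite} uses Luo's realization theorem for simplicial Hubbard trees, and our device of adding critical points at an end of a tree reverses the reduction step in \cite[\S 4]{Luo21}.

\subsection*{Outline of the paper}
The limit graph is constructed in \S\ref{sec:rays}, and in \S\ref{sec:clusters} we recover a component from it.
The upper bounds in Theorems \ref{thm:finite} and \ref{thm:sharp} are proved in \S\ref{sec:count}, and the lower bound in \S\ref{sec:examples}.
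Theorem \ref{thm:infinite} is proved in \S\ref{sec:infinite}.

\section{Limits of periodic rays}\label{sec:rays}
In this section and the next, we fix a bounded hyperbolic component $\PH$ and a sequence $g_n\in\PH$ converging to $f$. We write $q=q(f)$.

\subsection*{Rays and laminations}
Let $m_d(t)=dt$ on $\R/\Z$.
For $g\in\CL_d$, let $\psi_g:\{|w|>1\}\to \C\setminus K(g)$ be the inverse B\"ottcher map tangent to the identity at infinity. It depends continuously on $g$.
The ray of angle $t$ is $R_g(t)=\{\psi_g(e^{s+2\pi i t}): s>0\}$.
For $t\in\Q/\Z$ it lands at a point $z_g(t)$.
The {\em rational lamination} of $g$ is the equivalence relation $z_g(t)=z_g(t')$ on $\Q/\Z$.
We use the following known facts.
\begin{itemize}
\item[(R1)] The landing points of periodic rays are exactly the repelling and parabolic periodic points. The rays landing at such a point are finite in number and are periodic of the same period \cite[\S 18]{Mil06}. The rays landing on a given cycle form at most $d$ cycles \cite{Kiw02}.
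\item[(R2)] If a periodic ray lands at a repelling point, then for nearby polynomials it lands at the continuation of this point, and the closed ray varies continuously \cite{DH85}, \cite[Lemma B.1]{GM93}.
\item[(R3)] The rational lamination is constant on a bounded hyperbolic component and determines it. Indeed, the component contains a unique post-critically finite map \cite{McM88, Mil12}. This map is determined by a critical portrait \cite{Poi09}, which can be read from the lamination.
\end{itemize}
We write $\sim$ for the rational lamination of $\PH$.

\subsection*{The limit graph}
To avoid passing to subsequences, we take all limits in $n$ along a fixed non-principal ultrafilter. The phrase `for large $n$' means `for all $n$ in some member of the ultrafilter'.
For $t\in\Q/\Z$, let
$$
L(t)=\{\lim \psi_{g_n}(e^{s_n+2\pi i t}) : s_n>0,\ \lim s_n=0\}\subseteq K(f).
$$
The Hausdorff limit of the closed rays of angle $t$ is the continuum $R_f(t)\cup L(t)\cup\{\infty\}$.
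Hence $L(t)$ is a continuum containing $z_f(t)$ and $\lim z_{g_n}(t)$, and $f(L(t))=L(m_d(t))$.
If $t$ is periodic and $z_f(t)$ is repelling, then $L(t)=\{z_f(t)\}$ by (R2).

Let $\Theta$ be the finite set of periodic angles whose rays land at parabolic points of $f$. The {\em limit graph} is
$$
Z=\bigcup_{\tau\in\Theta}L(\tau).
$$
It is compact, satisfies $f(Z)=Z$, and contains all parabolic periodic points. It is empty if there are none.

Let $\Omega$ be the union of the full parabolic basins of $f$, and let $\Phi:\Omega\to\E$ be the quotient by grand orbits.
Fatou coordinates identify $\E$ with a disjoint union of at most $d-1$ cylinders $\C/\Z$, each containing the image of a critical point \cite[\S 10]{Mil06}.
Let $\E^*$ be $\E$ with the images of the critical points removed, and let $\Omega^*=\Phi^{-1}(\E^*)$.
Then $\E^*$ is a union of hyperbolic punctured spheres with at most $3(d-1)$ punctures in all, and $\Phi:\Omega^*\to\E^*$ is a covering map.
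Note that $\E^*$ depends only on $f$.

\begin{prop}\label{prop:graph}
The set $Z$ is the disjoint union of a finite set $F\subseteq J(f)$ of periodic points and of open arcs in $\Omega^*$. Moreover,
\begin{enumerate}
\item each arc converges at both ends to points of $F$, and only finitely many arcs leave any given neighborhood of $F$;
\item each point of $F$ is parabolic or is an endpoint of an arc;
\item $f:Z\to Z$ is a homeomorphism, $Z$ contains no critical point, and each arc is mapped to itself, preserving orientation, by $f^r$ for some $1\leq r\leq q$;
\item $\Phi$ maps each arc onto a non-contractible simple closed curve in $\E^*$, whose homotopy class has extremal length at most $(q\log d)/\pi$. Any two of these curves are equal or disjoint.
\end{enumerate}
\end{prop}

\subsection*{Rescaling limits}
Let $\tau\in\Theta$ have period $r$, and let $s_n>0$ tend to $0$. On $\Hp=\{\re w>0\}$, consider
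$$
h_n(w)=\psi_{g_n}(e^{s_nw+2\pi i\tau}).
$$
The escape rate of $h_n(w)$ is $s_n\re w$. So the maps $h_n$ are locally uniformly bounded, and they converge to a holomorphic map $h:\Hp\to K(f)$.
We call $h$ the {\em rescaling limit} with data $(\tau,s_n)$.
It satisfies
$$
h(\R_+)\subseteq L(\tau),\qquad f^r(h(w))=h(d^rw),
$$
and $f\circ h$ is the rescaling limit with data $(m_d(\tau),ds_n)$.

\begin{lem}\label{lem:rescale}
Let $h$ and $h'$ be non-constant rescaling limits with data $(\tau,s_n)$ and $(\tau',s_n')$.
\begin{enumerate}
\item The map $h$ is univalent, and $h(\Hp)\subseteq\Omega^*$.
\item If $h(w)=h'(w')$, then $\tau=\tau'$ and $\lim s_n'/s_n=w/w'$. In particular $w/w'>0$ and $h'(\zeta)=h(\zeta w/w')$ for all $\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Each $h_n$ is injective on $\{|\operatorname{Im} w|<\pi/s_n\}$, so $h$ is univalent by Hurwitz's theorem.
Its image is open and connected, so it lies in a bounded Fatou component $U$, and $f^r(U)=U$.
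If $U$ were attracting, a neighborhood of $h(1)$ would lie in $K(g_n)$ for large $n$, whereas $h_n(1)\notin K(g_n)$.
If $U$ were a Siegel disk, the orbit $h(d^{rj})$, $j\geq 1$, would return to $h(\{|w-1|<1/2\})$, contradicting univalence.
So $U$ is parabolic.

The map $h_n$ omits the critical orbits of $g_n$, so $h$ omits the forward critical orbits of $f$ by Hurwitz's theorem.
The same holds for each $f^j\circ h$. Thus $h$ omits the grand orbits of the critical points.

(2) By Hurwitz's theorem there are $w_n\to w$ with $h_n(w_n)=h_n'(w')$ for large $n$.
As $\psi_{g_n}$ is injective,
$$
s_nw_n+2\pi i\tau\equiv s_n'w'+2\pi i\tau' \pmod{2\pi i}.
$$
Since $s_n,s_n'\to 0$, we get $\tau=\tau'$ and $s_nw_n=s_n'w'$ for large $n$.
The last assertion follows from $h_n'(\zeta)=h_n(\zeta s_n'/s_n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
The arcs are the sets $h(\R_+)$ for non-constant rescaling limits $h$.
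By Lemma \ref{lem:rescale} they lie in $\Omega^*$, and any two are equal or disjoint.
Every point of $Z$ is $h(1)$ for some rescaling limit $h$. If $h$ is constant, this point is fixed by $f^r$ with $r\leq q$.
So the complement $F$ of the arcs in $Z$ is a finite set of periodic points.

(1) Lemma \ref{lem:rescale} gives $Z\cap h(\Hp)=h(\R_+)$, so each arc is open in $Z$.
Hence a compact subset of $Z\setminus F$ meets only finitely many arcs, and meets each of them in a compact set.
It follows that both ends of an arc accumulate only on $F$, and each end converges because $F$ is finite.

(2) By (1), all but finitely many arcs are small loops based at points of $F$.
So a point of $F$ that is not an endpoint is isolated in $Z$.
As each $L(\tau)$ is connected, such a point is $z_f(\tau)$ for some $\tau\in\Theta$, and is parabolic.
Endpoints are periodic points in the closure of a parabolic basin, so $F\subseteq J(f)$.

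(3) The map $f$ permutes $F$ and sends arcs to arcs.
Suppose $f(h(1))=f(h'(1))$ with $h,h'$ non-constant.
Lemma \ref{lem:rescale}(2), applied to $f\circ h$ and $f\circ h'$, gives $m_d(\tau)=m_d(\tau')$ and $s_n'/s_n\to1$.
Both angles are periodic, so $\tau=\tau'$ and $h=h'$.
Thus $f$ is injective on $Z$.
Points of $\Omega^*$ and periodic points of $J(f)$ are not critical.
The last assertion follows from $f^r(h(w))=h(d^rw)$.

(4) Suppose $f^i(h(w))=f^j(h(w'))$.
Lemma \ref{lem:rescale}(2) shows that $r$ divides $j-i$ and that $w=d^{j-i}w'$.
So $\Phi\circ h$ embeds the annulus $\Hp/\langle w\mapsto d^rw\rangle$ in $\E^*$.
This annulus has modulus $\pi/(r\log d)$, which gives the bound on extremal length.
Its core curve is non-contractible because the lift $h(\R_+)$ is not closed.
If the projections of two arcs meet, then some forward images of these arcs meet. These images then coincide, and so do the projections.
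\end{proof}

We denote by $\SC$ the set of free homotopy classes in $\E^*$ of the curves in Proposition \ref{prop:graph}(4).
The curves are disjoint, so $|\SC|\leq C$.

\section{Clusters}\label{sec:clusters}
In this section we recover the lamination $\sim$ from $\SC$ and a small amount of additional data.
Let $A\subseteq\Q/\Z$ be finite. A {\em coloring} $\chi:A\to\{1,\dots,d\}$ is {\em adapted} to $\PH$ if for all $t,t'\in A$,
$$
t\sim t' \iff m_d(t)\sim m_d(t')\ \text{ and }\ \chi(t)=\chi(t').
$$

\begin{prop}\label{prop:determine}
There are finite sets $\Aper,\Acrit\subseteq\Q/\Z$, depending only on $f$ and $\SC$, such that
\begin{enumerate}
\item $\Aper$ is a union of at most $C$ cycles of period at most $q$, and $|\Acrit|\leq Cq$;
\item the lamination $\sim$ is determined by $f$, by $\SC$, by its restriction to $\Aper$, and by any adapted coloring of $\Acrit$.
\end{enumerate}
\end{prop}

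\subsection*{Pullback of the limit graph}
Let $Z_k=f^{-k}(Z)$. Its {\em vertices} are the points of $f^{-k}(F)$, and its {\em edges} are the components of the preimages of the arcs of $Z$.
The arcs avoid the critical orbits, so $f^k$ maps each edge homeomorphically onto an arc, and Proposition \ref{prop:graph}(1) holds for $Z_k$ as well.
In particular, all but finitely many edges of $Z_k$ are small loops.
Hence two vertices lie in the same component of $Z_k$ if and only if they are joined by a finite chain of edges.

Taken over all $k$, the edges are exactly the lifts under $\Phi$ of the curves in Proposition \ref{prop:graph}(4).

\begin{lem}\label{lem:endpoints}
The set of pairs of endpoints of edges depends only on $f$ and $\SC$. The same holds for $F$, which consists of at most $C$ cycles. The rays landing on $F$ have period at most $q$.
\end{lem}
\begin{proof}
A smooth homotopy between two closed curves in $\E^*$ has tracks of bounded hyperbolic length.
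Lifting it, we move each lift of the first curve to a lift of the second, by a bounded distance in the hyperbolic metric of $\Omega^*$.
By the Schwarz lemma, the distance is also bounded in the Fatou component $U$ containing the two lifts.
Near $\partial U$, a bounded hyperbolic distance is a small Euclidean distance.
So the two lifts have the same endpoints, which proves the first claim.

The set $F$ consists of the parabolic periodic points and the periodic endpoints of edges, so it too is determined by $\SC$.
If two arcs $\gamma,\gamma'$ of $Z$ have homotopic projections, then $\gamma$ has the same endpoints as an edge over $\Phi(\gamma')$, and this edge is eventually mapped into the orbit of $\gamma'$.
So the endpoints of $\gamma$ and $\gamma'$ lie in the same cycles, and $F$ has at most $d-1+2|\SC|$ cycles.

Rays landing at parabolic points have period at most $q$ by definition.
Any other $x\in F$ is an endpoint of an arc fixed by $f^r$ with $r\leq q$.
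Near $x$, the map $f^r$ is an orientation preserving homeomorphism. It fixes the germ of this arc and permutes the finitely many rays landing at $x$, so it fixes each ray.
\end{proof}

We set $\Aper=\{t: z_f(t)\in F\}$. By Lemma \ref{lem:endpoints} and (R1), it has the form stated in Proposition \ref{prop:determine}.

\subsection*{Clusters and their degrees}
The {\em hull} $\widehat X$ of a compact set $X\subseteq\C$ is the union of $X$ and its bounded complementary components.
If $X\subseteq K(f)$, then $\widehat X\setminus X$ lies in the Fatou set.
Each component of $Z_k$ contains a vertex, and vertices lie in $J(f)$. So distinct components have disjoint hulls, and these hulls are the components of $\widehat{Z_k}=f^{-k}(\widehat Z)$.

A {\em cluster} is a component of some $\widehat{Z_k}$, or a singleton $\{z_f(t)\}$ with $t\in\Q/\Z$ that lies in no $\widehat{Z_k}$.

\begin{lem}\label{lem:cluster}
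Any two clusters are equal or disjoint. If $Y$ is a cluster, then $f(Y)$ is a cluster and $Y$ is a component of $f^{-1}(f(Y))$. A periodic cluster is a component of $\widehat Z$ or a repelling periodic point, and it contains no critical point.
\end{lem}
\begin{proof}
Let $X$ be a component of $Z$.
By Proposition \ref{prop:graph}(3), $f$ is injective on a neighborhood of $X$.
This neighborhood contains a Jordan curve surrounding $\widehat X$, and a polynomial that is injective on a Jordan curve is injective inside it.
So $f$ is univalent near $\widehat X$.

It follows that $f$ permutes the components of $\widehat Z$, and that each of them is a component of $f^{-1}(\widehat Z)$.
Pulling back, each component of $\widehat{Z_k}$ is a component of $\widehat{Z_{k+1}}$.
This gives all the claims for these clusters.
The remaining clusters are pre-repelling points, for which the claims are clear.
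\end{proof}

Clusters are full continua. So $f:Y\to f(Y)$ has a degree $\delta(Y)$, equal to one plus the number of critical points in $Y$ counted with multiplicity.
If $\delta(Y)=1$, then $f$ is univalent near $Y$. Otherwise we call $Y$ {\em critical}.

For $t\in\Q/\Z$, let $Y(t)$ be the cluster containing $z_f(t)$, and let $A(Y)=\{t: Y(t)=Y\}$.
Counting preimages of rays gives
\begin{equation}\label{eqn:degree}
|A(Y)|=\delta(Y)\,|A(f(Y))|.
\end{equation}

\begin{lem}\label{lem:contain}
For every $t\in\Q/\Z$ we have $L(t)\subseteq Y(t)$. In particular, $t\sim t'$ implies $Y(t)=Y(t')$.
\end{lem}
\begin{proof}
If $t$ is periodic, then $L(t)$ is a point or a connected subset of $Z$, and the inclusion holds.
In general we use induction on the pre-period: $L(t)$ is a connected subset of $f^{-1}(Y(m_d(t)))$ containing $z_f(t)$, so it lies in $Y(t)$.
If $t\sim t'$, then $\lim z_{g_n}(t)\in L(t)\cap L(t')$.
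\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:determine}]
Two landing points lie in the same cluster if and only if they are equal or joined by a finite chain of edges.
By Lemma \ref{lem:endpoints}, the partition of $\Q/\Z$ into the sets $A(Y)$ therefore depends only on $f$ and $\SC$.
By Equation \ref{eqn:degree}, so does the union $\Acrit$ of the sets $A(Y)$ over all critical clusters $Y$.

There are at most $d-1$ critical clusters, and they are strictly pre-periodic.
So the product of the degrees along the orbit of a cluster is at most $2^{d-1}$.
A critical cluster is eventually mapped to a periodic cluster $Y_0$.
Either $A(Y_0)\subseteq\Aper$, or $Y_0$ is a repelling point in the orbit of a critical point and $|A(Y_0)|\leq dq$ by (R1).
Equation \ref{eqn:degree} now gives $|\Acrit|\leq Cq$, which completes (1).

For (2), by Lemma \ref{lem:contain} it suffices to determine $\sim$ on each set $A(Y)$. We use induction on the pre-period of $Y$.
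\begin{itemize}
\item If $Y$ is a component of $\widehat Z$, then $A(Y)\subseteq\Aper$.
\item If $Y$ is any other periodic cluster, then all angles in $A(Y)$ are equivalent by (R2).
\item Suppose $Y$ is strictly pre-periodic and $\delta(Y)=1$. For large $n$, the map $g_n$ is injective on a fixed neighborhood of $Y$. By Lemma \ref{lem:contain}, this neighborhood contains $z_{g_n}(t)$ for all $t\in A(Y)$. So for $t,t'\in A(Y)$ we have $t\sim t'$ if and only if $m_d(t)\sim m_d(t')$.
\item If $Y$ is critical, then $\sim$ on $A(Y)$ is determined by $\sim$ on $A(f(Y))$ and the coloring.\qedhere
\end{itemize}
\end{proof}

\section{Counting bounded components}\label{sec:count}
In this section we count the possible values of the data in Proposition \ref{prop:determine}.

\subsection*{Curves}
We write $i(\cdot,\cdot)$ for the geometric intersection number.

\begin{lem}\label{lem:curves}
Let $X$ be a sphere with $b\geq 3$ punctures, and let $\ell\geq 1$. At most $C_b\,\ell^{2(b-3)}$ homotopy classes of simple closed curves on $X$ have extremal length at most $\ell$, where $C_b$ depends only on $b$.
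\end{lem}
\begin{proof}
All implied constants depend only on $b$.
By Bers' theorem \cite{Bus92} and Maskit's comparison of hyperbolic and extremal lengths \cite{Mas85}, there is a pants decomposition $\beta_1,\dots,\beta_{b-3}$ with $\Ext(\beta_j)=O(1)$.
We discard the $\beta_j$ and the peripheral and trivial classes.
Recall that $i(\alpha,\beta)^2\leq\Ext(\alpha)\Ext(\beta)$ \cite[Lemma 5.1]{Min93}.
So any two of our curves satisfy $i(\alpha,\alpha')\leq\ell$, and $a_j:=i(\alpha,\beta_j)=O(\sqrt\ell)$.

In Dehn--Thurston coordinates \cite{PH92}, the twist $T_j$ about $\beta_j$ changes the $j$-th twist parameter by $a_j$, and this parameter is $0$ if $a_j=0$.
Hence our curves lie in $O(\ell^{b-3})$ orbits of the group generated by the $T_j$.

Suppose $\alpha'=T_1^{k_1}\cdots T_{b-3}^{k_{b-3}}(\alpha)$, where we take $k_j=0$ if $a_j=0$. By \cite[Lemma 4.2]{Iva92},
$$
\ell\geq i(\alpha,\alpha')\geq\sum_j(|k_j|-2)\,a_j^2 .
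$$
So $|k_j|=O(\ell)$, and each orbit contains $O(\ell^{b-3})$ of our curves.
\end{proof}

\subsection*{Colorings}
\begin{lem}\label{lem:color}
For each non-empty finite set $A\subseteq\Q/\Z$, there is a family of at most $C|A|^{d-1}$ colorings of $A$ which contains a coloring adapted to each bounded hyperbolic component.
\end{lem}
\begin{proof}
Let $g\in\CL_d$ be hyperbolic, and let $G_g$ be the union of its closed rays with angles in $m_d(A)$.
This is a disjoint union of finitely many stars with arms going to infinity, and it contains no critical value.
So we can join the critical values to infinity by disjoint arcs in $\C\setminus G_g$, each ending along an external ray.

Let $\Sigma$ be the union of these arcs. Then $\C\setminus\Sigma$ is simply connected, and its preimage has $d$ components, on each of which $g$ is injective.
For $t\in A$, let $\chi(t)$ be the number of the component containing the closed ray of angle $t$.
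This coloring is adapted to the hyperbolic component of $g$.

For each of the at most $d-1$ arcs, record the interval of $(\R/\Z)\setminus m_d(A)$ that contains its angle at infinity.
There are at most $C|A|^{d-1}$ possible records.
The preimage of the recorded intervals consists of at most $d(d-1)$ intervals disjoint from $A$, and they cut $A$ into at most $d(d-1)$ groups of consecutive angles.
No end of $g^{-1}(\Sigma)$ lies between neighbors in a group, so $\chi$ is constant on each group.
Thus each record allows at most $d^{d(d-1)}$ colorings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
For each bounded component $\PH$ with $f\in\overline{\PH}$, choose a sequence in $\PH$ converging to $f$.
By (R3) and Proposition \ref{prop:determine}, $\PH$ is determined by $\SC$, the restriction of $\sim$ to $\Aper$, and a coloring of $\Acrit$.

By Proposition \ref{prop:graph}(4) and Lemma \ref{lem:curves}, there are at most $Cq^C$ possibilities for $\SC$.
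Fix one. This fixes $\Aper$ and $\Acrit$, and Lemma \ref{lem:color} leaves at most $Cq^{d-1}$ colorings.

The restriction of $\sim$ to $\Aper$ is invariant under the permutation $m_d$.
Choose representatives $\tau_1,\dots,\tau_b$ of the cycles in $\Aper$, where $b\leq C$.
The restriction is determined by the sets $\{k\in\Z:\tau_i\sim m_d^k(\tau_j)\}$, where $m_d^k$ denotes a power of this permutation.
Each set is empty or is a coset of a subgroup of index at most $q$.
So there are at most $(1+q^2)^{b^2}$ possibilities, and the theorem follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:sharp}]
Here $Z$, $\SC$ and $\Aper$ are empty, and all clusters are points. So a component is determined by a coloring of the set $A=\Acrit$, which depends only on $f$.
We may assume that $A\neq\emptyset$ and $N(f)\geq 1$.

Being a limit of maps in one bounded component, $f$ has a non-repelling cycle. This cycle is attracting or irrationally indifferent.
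So some critical value $v$ lies in the Fatou set or has an infinite orbit \cite[Theorems 8.6 and 11.17]{Mil06}. In particular $v\notin G_f$.

Fix an arc from $v$ to infinity in $\C\setminus G_f$ that ends along an external ray.
By Lemma \ref{lem:contain}, $G_{g_n}\to G_f$ for each of our sequences.
So for large $n$, one of the arcs in the proof of Lemma \ref{lem:color} can be taken to be a small perturbation of this fixed arc.
One entry of the record is then the same for all components, which leaves at most $C|A|^{d-2}\leq Cq^{d-2}$ colorings.
\end{proof}

\section{Bumping at a post-critically finite polynomial}\label{sec:examples}
In this section we prove the lower bound in Theorem \ref{thm:sharp}. The two preliminary steps are used again in \S\ref{sec:infinite}.

\subsection*{Components of bounded complexity}
Critical points are counted with multiplicity.

\begin{lem}\label{lem:complexity}
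For each $k$, only finitely many hyperbolic components of $\MP_d$ have at most one escaping critical point, depth at most $k$, and all attracting periods at most $k$.
\end{lem}
\begin{proof}
Bounded Fatou components of a polynomial are simply connected.
By McMullen's gluing construction \cite{McM88} (see also \cite[\S 5]{Mil12}), we can deform the Blaschke models of the dynamics on them continuously to monomials.
This surgery leaves the map unchanged outside the bounded Fatou components, and applies whether or not the Julia set is connected.
So each of our hyperbolic components contains a map whose non-escaping critical points have orbits of at most $2k$ points.

If no critical point escapes, such maps form an algebraic subset of the compact set $\CL_d$, which is finite.

Suppose one critical point $c$ escapes. The B\"ottcher coordinate $\varphi_g$ is then defined at $g(c)$, and by the wringing deformation of \cite{BH88} we can also arrange that $\varphi_g(g(c))=2$.
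In the affine variety of polynomials with marked critical points, these conditions define a closed analytic set.
It is bounded, because the maximal escape rate of the critical points is a proper function \cite{BH88}.
A compact analytic subset of an affine space is finite.
\end{proof}

\subsection*{Rabbit trees}
We use Poirier's theorem: an abstract angled Hubbard tree is realized by a post-critically finite polynomial if and only if it is expanding \cite{Poi10}.
The expansion condition holds automatically when no edge joins two Julia vertices.

Let $q,e\geq 2$.
Take a star $H_0$ with center $p$ and ends $x_j$, $j\in\Z/q$, in counterclockwise order and at equal angles.
Attach an edge $[x_0,c]$ at angle $1/2$ from $[x_0,p]$. Define
$$
p\mapsto p,\qquad x_j\mapsto x_{j+1},\qquad c\mapsto p,
$$
with local degree $2$ at $x_0$, local degree $e$ at $c$, and local degree $1$ elsewhere.
The Julia vertices $p$ and $c$ are not adjacent, so this tree is realized by a polynomial $P_{q,e}$ of degree $e+1$.

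Each edge $[x_j,p]$ is a closed internal ray of the Fatou component of $x_j$. Otherwise $P_{q,e}^q$ would map a subarc with both ends in the Julia set homeomorphically to itself, contradicting expansion.
The edges at $p$ are separated by external rays of period $q$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:sharp}]
Let $f=P_{q,d-1}$, so that $q(f)=q$.
For $g\in\MP_d$ near $f$, let $p(g)$ be the continuation of $p$, let $\mu(g)$ be its multiplier, and let $\kappa_g$ be its linearizing coordinate with derivative $1$.
Let $c_1,\dots,c_{d-2}$ be the critical points of $g$ near $c$.
Define a holomorphic map $\Xi$ to $\C^{d-1}$ whose coordinates are $\mu(g)$ and the elementary symmetric functions of the numbers $\kappa_g(g(c_i))$.

We claim that $f$ is isolated in its fiber.
If $\Xi(g)=\Xi(f)$, then all the $c_i$ are zeros of $g-p(g)$. This function has only $d-1$ zeros near $c$, so the $c_i$ coincide and
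$$
g(z)=p(g)+(z-p(g))(z-c_1)^{d-1}.
$$
Since $g$ is centered, $p(g)=-(d-1)c_1$ and $\mu(g)=(-dc_1)^{d-1}$. This leaves finitely many possibilities for $g$ and proves the claim.
As $\dim\MP_d=d-1$, the map $\Xi$ is open at $f$.

Let $\mu=\mu(f)$, and let $U_j(g)$ be the Fatou component containing the continuation of $x_j$.
Choose a compact fundamental segment for $f^q$ in $[x_j,p)$ near $p$, and let $I_j$ be its image under $\kappa_f$.
If $g$ is near $f$ and $\mu(g)=\mu$, then $\kappa_g^{-1}(I_j)\subseteq U_j(g)$.
The curve $\kappa_g^{-1}(\bigcup_{m\geq0}\mu^{-qm}I_j)$ is connected and lies in the Fatou set, so it lies in $U_j(g)$. It converges to $p(g)$.

Now fix integers $b_j\geq0$ with $\sum_j b_j=d-2$.
By openness of $\Xi$, there are maps $g$ arbitrarily close to $f$ with exactly $b_j$ of the values $g(c_i)$ in $U_j(g)$ for every $j$.
They are hyperbolic with connected Julia sets, depth at most $1$ and attracting period $q$.
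By Lemma \ref{lem:complexity}, a sequence of them converging to $f$ lies in a single component.

By (R2) and (R3), a fixed set of $q$ rays separating the $x_j$ lands at a common point throughout this component.
The number of critical values in each of the $q$ resulting sectors is constant on the component.
So different choices of $(b_j)$ give different components, and there are $\binom{q+d-3}{d-2}$ choices.
\end{proof}

\section{Infinite bumping}\label{sec:infinite}
In this section we prove Theorem \ref{thm:infinite}. Set $n_i=i(i+1)/2$. The main step is the following.

\begin{prop}\label{prop:modes}
Let $d\geq4$ and $q\geq3$. There is $f_q\in\partial\PH_d$ with the following property. For each $0\leq i\leq q-2$, it is a limit of hyperbolic polynomials that have depth $n_i+1$, exactly one escaping critical point, and a fixed point as their only attracting cycle in $\C$.
\end{prop}

\subsection*{A simplicial Hubbard tree}
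We start from the cubic polynomial $P_0=P_{q,2}$, with filled Julia set $K$.
Let $T_j$ be the component of $K\setminus\{p\}$ containing $x_j$.

The tree $P_0^{-1}(H_0)$ has $2q$ edges at $c$.
Label them counterclockwise by $e_0=[c,x_0],e_1,\dots,e_{2q-1}$, so that $e_m$ is mapped to $[p,x_{m+1}]$.
For $0\leq j\leq q-2$, let $S_j$ be the component of $K\setminus\{c\}$ entered by $e_{q-1-j}$.
The sets $S_j$ are distinct and lie in $T_0$.

Since $P_0^{-1}(p)=\{p,c\}$, the sets $S_j$, and the sets $T_j$ with $j\neq0$, are components of $P_0^{-1}(K\setminus\{p\})$. Hence
$$
P_0(S_j)=T_{-j},\qquad P_0(T_j)=T_{j+1}\quad(j\neq0).
$$
Pulling back $x_0$, we obtain an orbit $u_0\mapsto u_1\mapsto\cdots\mapsto u_M=x_0$, with $M=n_{q-1}$, which visits in turn
\begin{equation}\label{eqn:itinerary}
S_0;\quad S_1,T_{-1};\quad S_2,T_{-2},T_{-1};\quad\dots;\quad S_{q-2},T_{-(q-2)},\dots,T_{-1};\quad x_0 .
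\end{equation}
Thus $S_j$ is visited exactly once, at time $n_j$.

The star $H_0$ contains both critical values, so $P_0^{-M}(H_0)$ is a tree. Its edges are closed internal rays.
Let $H$ be the subtree spanned by $H_0$, $c$ and the points $u_n$.
It is invariant, $P_0$ maps its edges to edges, and each edge joins a Fatou vertex to a Julia vertex.

The Fatou vertex $u_0$ is the only spanning point in $S_0$, so it is an end of $H$.
We raise the local degree at $u_0$ from $1$ to $d-2$.
There is no angle condition at an end, so the result is an expanding abstract Hubbard tree of degree $d$.
Let $P\in\MP_d$ realize it. We now apply the following special case of \cite[Theorem 1.1 and Proposition 5.3]{Luo21}.

\begin{theorem}[Luo]
Let $P\in\MP_d$ be post-critically finite. Suppose that $P$ maps edges to edges for some finite simplicial structure on its Hubbard tree, and that this tree has a fixed branch point $p\in J(P)$.
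Then there is a geometrically finite $f\in\partial\PH_d$ and a conjugacy from $J(P)$ to $J(f)$ that preserves external angles and sends $p$ to a parabolic fixed point.
\end{theorem}

Let $f=f_q$ be this polynomial. We keep the names $p$ and $c$ for the corresponding points of $J(f)$.
Let $U_j$ and $W$ be the Fatou components corresponding to $x_j$ and $u_0$.
The critical points of $f$ are the simple critical point $c$, one critical point in $U_0$, and $d-3$ critical points in $W$.
The $U_j$ form the only cycle of bounded Fatou components. So $p$ has exactly $q$ attracting petals, and its multiplier $\lambda$ is a primitive $q$-th root of unity.

\subsection*{Letting a critical point escape}
\begin{lem}\label{lem:escape}
Let $R$ be a ray landing at $p$. There are polynomials $g_j\to f$ of degree $d$, with critical points $c_j\to c$, such that
\begin{enumerate}
\item $g_j(c_j)$ is joined to infinity by an arc $\sigma_j$ in the basin of infinity of $g_j$. The arc $\sigma_j$ agrees with $R$ outside a fixed disk, and lies within $o(1)$ of $\overline R$;
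\item $g_j$ has an attracting fixed point at $p$. For some $n_*$ independent of $j$, the map $g_j^{n_*}$ sends all critical points other than $c_j$ into its immediate basin $B_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Translate so that $p=0$, and consider
$$
g_{\epsilon,\delta}(z)=(1-\delta)\bigl(f(z)+\epsilon z^2\bigr),\qquad \epsilon\in\C,\quad \delta\geq0,
$$
for small $\epsilon$ and $\delta$.
The terms of order $2,\dots,q$ at $0$ are non-resonant. So in a local coordinate $\zeta$ depending analytically on the parameters, the map takes the form
$$
\zeta\mapsto(1-\delta)\lambda\zeta\bigl(1+b\zeta^q+O(\zeta^{q+1})\bigr).
$$
Here $b\neq0$ because $f$ has exactly $q$ petals. In terms of $w=-1/(qb\zeta^q)$, this reads
\begin{equation}\label{eqn:normal}
w\mapsto(1-\delta)^{-q}\bigl(w+1+O(|w|^{-1/q})\bigr),
\end{equation}
uniformly in the parameters.

Fix a large $\rho$.
By Equation \ref{eqn:normal}, the union $\Pi$ of the $q$ petals $\{\re w>\rho\}$ is forward invariant and is attracted to $0$.
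For $\delta>0$ the point $0$ is attracting, and $\Pi$ lies in its immediate basin, since each petal is connected and has $0$ in its closure.
Some iterate $f^{n_*}$ sends all critical points other than $c$ into $\Pi$, and this is an open condition.
So (2) holds for all small $\epsilon$ and all small $\delta>0$.

For (1), first let $\delta=0$ and write $g_\epsilon=g_{\epsilon,0}$.
By Equation \ref{eqn:normal}, the local inverse of $g_\epsilon$ preserves $\{\re w<-\rho\}$, and its iterates converge there to $0$, uniformly in $\epsilon$.
The ray $R$ is invariant under $f^q$, so its tail lies in this region for $\epsilon=0$.
Choose a point $y$ far down this tail, and let $I$ be the segment of $R$ from $y$ to $f^q(y)$.
For small $\epsilon$, perturb $I$ slightly to a path $I_\epsilon$ from $y$ to $g_\epsilon^q(y)$ in the basin of infinity of $g_\epsilon$.

Using the local inverse, set $y_j(\epsilon)=g_\epsilon^{-qj}(y)$.
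The paths $g_\epsilon^{-qj}(I_\epsilon),\dots,g_\epsilon^{-q}(I_\epsilon)$, followed by the part of $R$ from $y$ to infinity, join $y_j(\epsilon)$ to infinity in the basin of infinity.
As $\epsilon\to0$, they lie within $o(1)$ of $\overline R$, uniformly in $j$.

The continuation of the critical value $f(c)=0$ is $v(\epsilon)=c^2\epsilon+O(\epsilon^2)$, and $c\neq0$.
The functions $y_j$ are holomorphic and tend to $0$ uniformly.
By Rouch\'e's theorem, there are $\epsilon_j\to0$ with $v(\epsilon_j)=y_j(\epsilon_j)$.
So (1) holds for $g_{\epsilon_j}$, after we replace the path by a simple arc contained in it.
It still holds for $g_j=g_{\epsilon_j,\delta_j}$ if $\delta_j>0$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:modes}]
Fix $0\leq i\leq q-2$.
Choose a ray of $P$ that lands at $p$ between the edges $[p,x_{-i-1}]$ and $[p,x_{-i}]$.
The edges of $H$ at $c$ are $e_0,\dots,e_{q-1}$, at consecutive angles $1/(2q)$.
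So one preimage of the ray lands at $c$ between $e_{q-2-i}$ and $e_{q-1-i}$, and another lands at $c$ between $e_{q-1}$ and $e_0$.
These two rays separate the parts of $H$ in $S_0,\dots,S_i$ from the rest of $H$.

Let $R$ be the ray of $f$ with the chosen angle, and let $\Gamma$ be the union of the two closed preimages of $R$ landing at $c$.
Call the side of $\Gamma$ containing $p$ the {\em near} side.
By the itinerary \ref{eqn:itinerary},
\begin{itemize}
\item $W$ and $f^{n_i}(W)$ lie on the far side;
\item all the $U_j$, and $f^n(W)$ for all $n>n_i$, lie on the near side.
\end{itemize}

Let $g_j$, $c_j$, $\sigma_j$ and $B_j$ be given by Lemma \ref{lem:escape}.
The map $g_j$ is hyperbolic, only $c_j$ escapes, and $p$ is the only attracting cycle in $\C$.
The component $\Gamma_j$ of $g_j^{-1}(\sigma_j)$ through $c_j$ is a properly embedded line in the basin of infinity.
It lies in a thin strip around $\Gamma$ and runs from one end of the strip to the other.
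Let $V_j$ be its side containing $p$.
For large $j$, the first $n_*$ iterates of each critical point other than $c_j$ lie on the same side as the corresponding iterates for $f$.
In particular, $V_j$ contains exactly one critical point.

The other components of $g_j^{-1}(\sigma_j)$ are slits going to infinity.
So $V_j\setminus g_j^{-1}(\sigma_j)$ is simply connected, and it is mapped properly onto $\C\setminus\sigma_j$. By the Riemann--Hurwitz formula, the degree is $2$.
On the other hand, $B_j\subseteq V_j$, and $g_j:B_j\to B_j$ has degree at least $2$. Therefore
$$
g_j^{-1}(B_j)\cap V_j=B_j .
$$

We apply this identity backwards from time $n_*$, which we may take larger than $n_i$.
The critical point coming from $U_0$ stays in $V_j$, so it lies in $B_j$.
A critical point coming from $W$ lies in $V_j$ at all times $n$ with $n_i<n\leq n_*$, and lies outside $V_j$ at time $n_i$. So it first enters $B_j$ at time $n_i+1$.
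The escaping critical point lies in the basin of infinity, which is a fixed Fatou component.
Hence $g_j$ has depth $n_i+1$.
Finally, conjugation by affine maps tending to the identity makes the $g_j$ monic and centered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Let $d\geq4$.
Let $\mathcal W_i$ be the set of hyperbolic polynomials that have depth $n_i+1$, exactly one escaping critical point, and a fixed point as their only attracting cycle in $\C$.
By Lemma \ref{lem:complexity}, $\mathcal W_i$ is a finite union of hyperbolic components.

By Proposition \ref{prop:modes}, $f_q\in\overline{\mathcal W_i}$ for all $q\geq i+3$.
Since $\partial\PH_d$ is compact, a subsequence of $f_q$ converges to some $f\in\partial\PH_d$, and $f\in\overline{\mathcal W_i}$ for every $i$.
So for each $i$, the map $f$ lies in the closure of a component of depth $n_i+1$.
These components are distinct. As $f$ is not hyperbolic, it lies on the boundary of each of them.

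Now let $d\leq3$ and $f\in\MP_d$.
The polynomials whose critical points all escape form a single component \cite{BDK91}, and bounded components are covered by Theorem \ref{thm:finite}.
This leaves the cubic components with exactly one escaping critical point. They have depth $0$ and a single attracting cycle in $\C$.
By Lemma \ref{lem:complexity}, it suffices to bound the period $k$ of this cycle when $f$ lies in the closure of the component.

Along a sequence tending to $f$, the cycle converges to one of the finitely many non-repelling cycles of $f$.
Let $\ell$ be the period of this cycle of $f$. Let $r$ be the order of its multiplier if that is a root of unity whose order divides $k/\ell$, and let $r=1$ otherwise.
A point of the cycle has the same multiplicity as a fixed point of $f^k$ and of $f^{r\ell}$.
So for maps near $f$, all nearby fixed points of the $k$-th iterate are fixed by the $r\ell$-th iterate.
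Hence $k\leq r\ell$, which is bounded in terms of $f$.
\end{proof}

\end{document}
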